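\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}

\newcommand{\SL}{{\rm SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\renewcommand{\P}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\oG}{\mathcal G}
\newcommand{\oP}{\mathcal P}
\newcommand{\oT}{\mathcal T}
\newcommand{\Bc}{\mathscr B}
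\newcommand{\Fc}{\mathscr F}
\newcommand{\ep}{\varepsilon}

\title[A local limit theorem with atomic limit]{Random walks on semisimple Lie groups:\\ a local limit theorem with atomic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bougerol's local limit theorem has been conjectured to hold for every finitely supported random walk whose steps generate a dense subsemigroup of a semisimple Lie group. We disprove this in every semisimple group $G$ with finite center and no compact factors, and inside every finitely generated dense subgroup $\Gamma$ with algebraic entries. We construct a generating set of $\Gamma$ whose simple random walk satisfies a different local limit theorem: $\rho^{-n}n^{3/2}\mu^{*n}$ converges to a purely atomic Radon measure on $G$. The walk does not equidistribute, and its averaging operator on the Furstenberg boundary has no spectral gap. The theorem also covers Zariski dense discrete subgroups. It gives simple random walks on $\SL_d(\Z)$, and on every other lattice, whose return probability is asymptotic to $c\rho^nn^{-3/2}$.
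\end{abstract}

\maketitle

\noindent\textbf{Keywords:} random walks on Lie groups, local limit theorem, dense subgroups, spectral gap, self-avoiding paths.

\medskip
\noindent\textbf{Mathematics Subject Classification 2020:} \texttt{60B15, 22E40, 60G50, 05C81}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a non-compact connected semisimple Lie group with finite center, such as $\SL_2(\C)$ or $\SL_d(\R)$. A probability measure $\mu$ on $G$ defines random products $S_n=g_n\cdots g_1$ with independent factors of law $\mu$. Scalar observables of $S_n$ are well understood. Le Page \cite{LP82} derived a Local Limit Theorem (LLT) for the norm cocycle from a spectral gap; see \cite{BQ16} for the general theory and \cite{GQX26} for the operator norm. On $\SL_2(\C)$, Dinh, Kaufmann and Wu \cite{DKW} found a spectral gap on a Sobolev space and reached the optimal moment condition. None of these theorems requires any smoothness of $\mu$.

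Much less is known about the law $\mu^{*n}$ of the matrix $S_n$ itself. Assume that $\mu$ has a finite second moment and that its support generates a dense semigroup. When $\mu$ is absolutely continuous, Bougerol \cite{Bou81} proved that
\begin{equation}\label{eq:bougerol}
\lim_{n\to\infty}\rho^{-n}n^{\ell/2}\,\mathbf E\big(f(S_n)\big)=\int_G f(g)\,\psi(g)\,dg\qquad\text{for all } f\in C_c^\infty(G).
\end{equation}
Here $\rho$ is the spectral radius of convolution by $\mu$ on $L^2(G)$, the function $\psi$ is continuous and positive, and $\ell$ is the real rank plus twice the number of indivisible positive roots.

It is conjectured that \eqref{eq:bougerol} holds without absolute continuity, the main case being that of finitely supported measures; see the introduction of \cite{Kog22}. A weaker question, in the tradition of Kazhdan \cite{Kaz65}, is whether such walks \emph{equidistribute}, in the sense that some normalization of $\mu^{*n}$ converges to a non-zero absolutely continuous measure. We refer to \cite{Bre04} for a survey. Local limit theorems without smoothness are known on compact groups, for isometries acting on Euclidean space \cite{Var15} and on nilpotent groups \cite{BB23}. In the semisimple case, the closest result is due to Kogler \cite{Kog22}. Building on \cite{BIS17}, he proved \eqref{eq:bougerol} on the symmetric space of a simple group for certain finitely supported measures close to the identity. Such measures exist in every countable dense subgroup with algebraic entries.

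Our main result shows that the conjecture is false, and that even equidistribution fails. We say that $\Gamma\subset G$ has \emph{algebraic entries} if this is true of all the matrices $\Ad\gamma$, $\gamma\in\Gamma$, in some basis of the Lie algebra. We call $\Gamma$ \emph{Zariski dense} if $\Ad\Gamma$ and $\Ad G$ have the same Zariski closure. Dense subgroups are Zariski dense.

\begin{mainthm}[LLT with atomic limit]\label{thm:main}
Let $G$ be a non-compact connected semisimple Lie group with finite center and no compact factors. Let $\Gamma$ be a finitely generated Zariski dense subgroup which has algebraic entries or is discrete. Then every finite subset of $\Gamma$ is contained in a finite symmetric generating set $\Sigma$ whose uniform measure $\mu$ has the following property.

There are $0<\rho<1$ and a function $h:\Gamma\to(0,\infty)$ such that, for every compact set $Q\subset G$,
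\[
\sum_{\gamma\in\Gamma\cap gQ}h(\gamma)\le C_Q\qquad\text{and}\qquad
\sum_{\gamma\in\Gamma\cap gQ}\Big|\rho^{-n}n^{3/2}\,\mathbf P(S_n=\gamma)-h(\gamma)\Big|\le\frac{C_Q}{n},
\]
where $C_Q$ does not depend on $g\in G$ or $n\ge1$. In particular, $\rho^{-n}n^{3/2}\mu^{*n}$ converges to the purely atomic Radon measure $\sum_{\gamma}h(\gamma)\delta_\gamma$, in total variation on compact sets.
\end{mainthm}

Thus the limit in \eqref{eq:bougerol} need not have a density. In higher rank the exponent also changes: for $\SL_d(\R)$ it is $3/2$ instead of $(d^2-1)/2$.

The theorem has a spectral counterpart. Let $\lambda_G$ and $\lambda_\Gamma$ be the left regular representations of $G$ and of the abstract group $\Gamma$. Let $\oP$ be the average under $\mu$ of the quasi-regular representation on $L^2(G/P)$, where $P$ is a minimal parabolic subgroup. For $G=\SL_2(\C)$ and symmetric $\mu$ one has
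\[
\oP u(x)=\int_G e^{-2\sigma(g,x)}u(gx)\,d\mu(g),\qquad x\in\P^1,
\]
where $\sigma$ is the norm cocycle. This is the perturbed Markov operator of \cite{DKW} with the parameter $i\xi$ replaced by $-2$.

\begin{maincor}[No equidistribution and no spectral gap]\label{cor:dense}
In Theorem \ref{thm:main}, suppose that $\Gamma$ is dense. Then:
\begin{enumerate}
\item For every compact neighborhood $Q$ of the identity $e$, the conditional probability $\mathbf P(S_n=e\mid S_n\in Q)$ has a positive limit. No normalization of $\mu^{*n}$, or of its image in the symmetric space, has a non-zero absolutely continuous limit point.
\item $\|\lambda_G(\mu)\|=\|\lambda_\Gamma(\mu)\|=\rho$.
\item The essential spectral radius of $\oP$ is equal to its norm.
\end{enumerate}
\end{maincor}

On a compact simple group, every finitely supported symmetric measure with algebraic entries generating a dense subgroup has a spectral gap, by Bourgain--Gamburd \cite{BG08} and Benoist--de Saxc\'e \cite{BS16}. Part (3) shows that the corresponding statement fails for non-compact groups. Together with \cite{Kog22}, it shows that the spectral gap depends on the measure chosen on $\Gamma$. We make no claim about a prescribed generating set. For dense subgroups, the arithmetic hypothesis cannot simply be removed from Theorem \ref{thm:main}; see Proposition \ref{prop:liouville}.

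For discrete groups, Theorem \ref{thm:main} is an LLT in the classical sense.

\begin{maincor}[LLT on lattices]\label{cor:lattice}
Let $G$ be as in Theorem \ref{thm:main}. Every lattice in $G$, for instance $\SL_d(\Z)$ with $d\ge2$, has a finite symmetric generating set whose simple random walk satisfies $\mathbf P(S_n=e)\sim c\,\rho^n n^{-3/2}$ with $c>0$.
\end{maincor}

This asymptotic law holds for all aperiodic symmetric finitely supported walks generating a non-abelian free group \cite{Lal93} or a non-elementary hyperbolic group \cite{Gou14}. On other groups the exponent may depend on the measure \cite{Car89}. To our knowledge, no LLT was known for any finitely supported walk generating $\SL_d(\Z)$ when $d\ge3$.

The proof of Theorem \ref{thm:main} has two independent parts. A \emph{word} is a finite sequence of elements of $\Sigma$, its \emph{subwords} consist of consecutive letters, and $\overline w$ denotes the product of the word $w$. We call a word \emph{tight} if it has no subword $s^{-1}ws$ with $s\in\Sigma$ and $\overline w=e$, where $w$ may be empty. Self-avoiding paths in the Cayley graph are tight, and so are simple cycles of length at least three. The first part is a criterion valid for any group.

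\begin{mainthm}[LLT on Cayley graphs]\label{thm:criterion}
There is an absolute constant $\ep_0>0$ with the following property. Let $\Sigma\ni e$ be a finite symmetric generating set of a group $\Gamma$, let $\mu$ be its uniform measure and let $\rho=\|\lambda_\Gamma(\mu)\|$. Assume that, for every $L\ge1$, each element of $\Gamma$ is the product of at most $(\ep_0/\rho)^L$ tight words of length $L$. Then, for every $\gamma\in\Gamma$, the sequence $\rho^{-n}n^{3/2}\mu^{*n}(\gamma)$ has a finite positive limit.
\end{mainthm}

The second part verifies this assumption, with open subsets of $G$ in place of points.

\begin{mainthm}[Counting tight words]\label{thm:count}
Let $G$ and $\Gamma$ be as in Theorem \ref{thm:main}, where $G$ has trivial center. Let $\Sigma_0\ni e$ be a finite symmetric generating set of $\Gamma$. There are a neighborhood $V$ of $e$ in $G$, constants $C,\eta>0$, and symmetric sets $\Sigma_0\subset\Sigma\subset\Gamma$ of arbitrarily large finite cardinality $q$ such that:
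\begin{enumerate}
\item the uniform measure $\mu$ on $\Sigma$ satisfies $\|\lambda_\Gamma(\mu)\|\le Cq^{-1/2}$;
\item for all $g\in G$ and $L\ge1$, at most $q^{(1/2-\eta)L}$ tight words of length $L$ have their product in $gV$.
\end{enumerate}
\end{mainthm}

We obtain $\Sigma$ by adding to $\Sigma_0$ many strongly proximal elements in general position. After a first reduction, only words in which almost all letters form non-crossing pairs $s^{-1},s$ remain to be counted. The difficulty comes from the density of $\Gamma$. A subword may be extremely close to $e$, in which case it stays bounded after conjugation by any word of moderate length. Such subwords may also be nested. We control them through collision probabilities at all scales. Random conjugation compares each scale with the next smaller one. At the smallest scale, Liouville's inequality turns collisions into equalities, and these are rare by a ping-pong argument at the other places of the number field.

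Several ingredients are borrowed. The use of proximal elements and of other places goes back to Tits \cite{Tit72} and Abels--Margulis--Soifer \cite{AMS95}. The alignment of almost rank one matrices is close to that of \cite{Pen24}. We use Powers' averaging argument \cite{Pow75}, with overlapping ping-pong sets as in \cite{BB25}. Expansion of pairs of points is used in a similar way in \cite{GKM22}, and arithmetic separation in \cite{BG08}. For Theorem \ref{thm:criterion} we start from the determinant formula for loop-erased walks \cite[Chapter 9]{LL10} and solve it as a fixed point equation in a suitable Banach space. This gives an analytic continuation of the function $\Phi$ in the classical functional equation for the Green function \cite[Section 9]{Woe00}. The last step is a perturbation of the semicircle law, in the spirit of Bercovici--Voiculescu \cite{BV95}.

\medskip
\noindent\textbf{Organization.} Section \ref{sec:prelim} contains preliminary lemmas, and Section \ref{sec:set} constructs $\Sigma$. Sections \ref{sec:pairings} and \ref{sec:conj} contain the counting estimates, from which Theorem \ref{thm:count} is deduced in Section \ref{sec:count}. Section \ref{sec:cayley} proves Theorem \ref{thm:criterion} and can be read on its own. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:LLT}.

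\medskip
\noindent\textbf{Notations.} We write $|\nu|$ for the mass of a positive measure $\nu$. In Sections \ref{sec:prelim} to \ref{sec:count}, the data $G,\Gamma,\Sigma_0$ are those of Theorem \ref{thm:count}. The letter $C$ denotes constants which may change from line to line. In those sections they depend on these data but never on $q$.

\section{Preliminary results}\label{sec:prelim}

\subsection{Proximal representations}
Let $\g$ be the Lie algebra of $G$. We identify $G$ with $\Ad G$ and denote its Zariski closure by $\bG$. This is a connected semisimple group of adjoint type. It is defined over a field $\K\subset\R$ with $\Gamma\subset\bG(\K)$. We take a number field for $\K$ if $\Gamma$ has algebraic entries. Otherwise $\Gamma$ is discrete, and we take $\K=\R$.

A linear map over a local field is \emph{proximal} if it has a unique eigenvalue of maximal absolute value, counted with multiplicity. We use the following result; see \cite{AMS95} and \cite[Lemma 6.25]{BQ16}. Suppose that finitely many representations of a group over local fields are strongly irreducible, and that the image of each contains a proximal map. Then some element of the group is proximal in all of them.

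\begin{lemma}\label{lem:reps}
There are a finite family $(E_i)_{i\in I}$ of irreducible algebraic representations of $\bG$ over completions $\K_i$ of $\K$, of dimension at least two, a subset $I_0\subset I$ and an element $a\in\Gamma$ such that:
\begin{enumerate}
\item the $E_i$, $i\in I_0$, are faithful real representations of the simple factors of $G$, one for each factor;
\item a subset of $G$ which is bounded in every $\End(E_i)$, $i\in I_0$, is relatively compact;
\item a subset of $\Gamma$ which is bounded in every $\End(E_i)$, $i\in I$, is finite;
\item $a$ and $a^{-1}$ are proximal in every $E_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the pairs formed by a completion $\K_v$ and a $\K_v$-simple factor $\mathbf H$ of $\bG$ such that the image of $\Gamma$ in $\mathbf H(\K_v)$ is unbounded. When $\K=\R$ we only consider $\K_v=\R$. There are finitely many such pairs, because $\Gamma$ is finitely generated. They form the set $I$. The subset $I_0$ corresponds to the given embedding $\K\subset\R$. It contains all the simple factors of $G$, since these are non-compact and compact real linear groups are algebraic.

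Fix a pair. The group $\Gamma$ acts irreducibly on the Lie algebra $\mathfrak h$ of $\mathbf H(\K_v)$, so the trace form is non-degenerate on the algebra spanned by its image. As the image is unbounded, so are its traces. Hence some $\gamma$ has an eigenvalue of absolute value greater than one. It is then proximal, with top eigenvalue of absolute value greater than one, in an irreducible summand $E_i$ of an exterior power of $\mathfrak h$. This representation is non-trivial. Since $\mathbf H$ is adjoint and $\K_v$-simple, it is a closed embedding into $\SL(E_i)$. This gives (1) and (2), and also (3) in the discrete case. In the algebraic case, a set as in (3) is bounded at all places and integral outside a finite set of places, so it is finite.

Since $\bG$ is connected, the $E_i$ and their duals are strongly irreducible for $\Gamma$. An element is proximal in $E_i^*$ exactly when its inverse is proximal in $E_i$. So (4) follows from the result quoted above.
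\end{proof}

\subsection{Collisions}
Fix a Euclidean norm on $\g$ and set $B(t):=\exp\{X\in\g:\|X\|<t\}$. Choose $0<r<1$ so small that $\exp$ is a bi-Lipschitz chart on $\{\|X\|<r\}$ and that $\|\ad X\|<1$ there. The matrix exponential is injective on matrices of spectral radius less than $\pi$. Therefore, for $\|X\|<r$, $g\in G$ and $t\le r$,
\begin{equation}\label{eq:log}
g\exp(X)g^{-1}\in B(t)\quad\Longleftrightarrow\quad\|\Ad(g)X\|<t.
\end{equation}
We fix an open symmetric neighborhood $V$ of $e$ with $V^2\subset B(r)$.

For a finitely supported positive measure $\nu$ on $G$ and $W\subset G$, define
\[
\Col_W(\nu):=(\nu\otimes\nu)\{(x,y):x^{-1}y\in W\}.
\]
This quantity is invariant under left translation of $\nu$, and $\Col_G(\nu)=|\nu|^2$.

\begin{lemma}\label{lem:convex}
There is $C_0\ge1$, depending only on $G$, such that for $W=G$ or $W=B(t)$ with $t\le r$, every convex combination of measures satisfies
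\[
\Col_W\Big(\sum_l p_l\nu_l\Big)\le C_0\sum_l p_l\Col_W(\nu_l).
\]
\end{lemma}

\begin{proof}
The case $W=G$ is clear. For $W=B(t)$, take a maximal $ct$-separated set for the left invariant Riemannian metric, where $c>0$ is a small constant. It gives a partition of $G$ into cells $Z$ such that $Z^{-1}Z\subset W$ and $ZW$ meets at most $C_0$ cells. Then
\[
\sum_Z\nu(Z)^2\le\Col_W(\nu)\le C_0\sum_Z\nu(Z)^2,
\]
and $\sum_Z\nu(Z)^2$ is a convex function of $\nu$.
\end{proof}

\section{The generating set $\Sigma$}\label{sec:set}

The next proposition lists all the properties of $\Sigma$ that we use. It is essential that $D$ and $A$ do not depend on the number of generators.

\begin{proposition}\label{prop:set}
There are integers $D,A\ge1$ such that, for every large even integer $m$, one can find a symmetric set $\Sigma_1\subset\Gamma\setminus\Sigma_0$ with $m$ elements and a number $\Lambda\ge3$ with the following properties. Here $\Sigma:=\Sigma_0\cup\Sigma_1$ and $q:=\#\Sigma$.
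\begin{enumerate}
\item \emph{Alignment.} There are a map $\theta:G\to\Sigma_1$ and, for each $b\in\Gamma$, a set $\Sigma_0\subset\Sigma(b)\subset\Sigma$ with at most $D$ elements, such that the following holds. If $k\ge1$, $s_1,\dots,s_k\in\Sigma_1$ and $b_1,\dots,b_k\in\Gamma$ satisfy
\[
s_j^{-1}\notin\Sigma(b_j)\ \ (j\le k)\qquad\text{and}\qquad s_{j+1}\notin\Sigma(b_j)\cup\{s_j^{-1}\}\ \ (j<k),
\]
then $\theta(s_1b_1\cdots s_kb_kv)=s_1$ for every $v\in V$.

\item \emph{Ping-pong.} For $i\in I$ and $s\in\Sigma_1$ there are open sets $U_{s,i},R_{s,i}\subset\P(E_i)$ such that $s$ maps the complement of $R_{s,i}$ into $U_{s,i}$. No point of $\P(E_i)$ lies in more than $D$ of the $R_{s,i}$. For each $b\in\Gamma\setminus\{e\}$ there is an index $i=i(b)$, which belongs to $I_0$ if $b\notin V$, such that $bU_{s,i}\cap U_{s,i}=\varnothing$ for all but at most $D$ letters $s\in\Sigma_1$.

\item \emph{Expansion.} We have $\|\Ad s\|\le\Lambda^A$ for all $s\in\Sigma$. For each $X\in\g$, all but at most $D$ letters $s\in\Sigma_1$ satisfy $\|\Ad(s^{-1})X\|\ge\Lambda\|X\|$.

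\item \emph{Separation.} If a word $w$ of length $L\ge1$ satisfies $\overline w\in B(\Lambda^{-AL})$, then $\overline w=e$.

\item \emph{Spectral radius.} The uniform measure $\mu$ on $\Sigma$ satisfies $\|\lambda_\Gamma(\mu)\|\le Cq^{-1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with an abstract set $\Sigma_1$ of $m$ symbols, an involution $s\mapsto s^{-1}$ without fixed points, and signs $\epsilon_s=-\epsilon_{s^{-1}}$. We will choose elements $h_s\in\Gamma$, then a large integer $N$, and realize the symbols as
\[
s:=h_s\,a^{\epsilon_sN}\,(h_{s^{-1}})^{-1}.
\]
This is compatible with inversion. In each $E_i$, suitable scalar multiples of $a^{\pm N}$ converge, as $N\to\infty$, to rank one maps $x^\pm\otimes f^\pm$. We omit the index $i$ from this notation. Hence scalar multiples of $s$ converge to $x_s\otimes f_s$, where
\[
x_s:=h_sx^{\epsilon_s}\qquad\text{and}\qquad f_s:=f^{\epsilon_s}\circ(h_{s^{-1}})^{-1}.
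\]
Let $p^\pm$ be the spectral projection of $\Ad a^{\mp1}$ on $\g$ associated with the eigenvalues of modulus greater than one. It is non-zero on every simple ideal of $\g$, because $a^{\mp N}$ grows exponentially in every $E_i$, $i\in I_0$.

\medskip
\noindent\textbf{General position.} Consider the following regular maps of $(h,h')\in\bG\times\bG$, with all choices of signs and of $i\in I$:
\begin{itemize}
\item[(a)] $f^\pm(h^{-1}\beta h'x^\pm)$, where $\beta\in\End(E_i)$ is non-zero;
\item[(b)] $f^\pm(h^{-1}y)$, where $y\in E_i$ is non-zero;
\item[(c)] $\beta hx^\pm\wedge hx^\pm$, with equal signs, where $\beta\in\End(E_i)$ is not scalar;
\item[(d)] $p^\pm\Ad(h^{-1})X$, where $X\in\g$ is non-zero.
\end{itemize}
None of them vanishes identically. For (a) and (b) this follows from irreducibility. If (c) vanished, the orbit $\Gamma x^\pm$ would lie in the union of the eigenspaces of $\beta$, which contradicts strong irreducibility. For (d), the orbit of $X$ spans a non-zero ideal.

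These maps have bounded degree. So there is a space $\Fc\subset\K[\bG\times\bG]$, of finite dimension $D_0$, which contains all their coordinates after extension of scalars to the relevant $\K_i$. Assume $m\ge2D_0$. We require that, for any $2D_0$ distinct symbols $s_1,s_1',\dots,s_{D_0},s_{D_0}'$, evaluation at the points $(h_{s_l},h_{s_l'})$ be injective on $\Fc$. We also fix one representation $E$ among the $E_i$, $i\in I_0$, and require that the points $[x_s]\in\P(E)$ be distinct.

These are finitely many non-empty Zariski open conditions on the irreducible variety $\bG^m$. So they hold for some $(h_s)\in\Gamma^m$, which we now fix. A map of type (a) then cannot vanish at $D_0$ pairs $(h_s,h_{s'})$ whose indices are all distinct. A map of type (b), (c) or (d) vanishes at fewer than $D_0$ of the $h_s$. Put $D:=8D_0+\#\Sigma_0$ and assume $m\ge D+2$. All the auxiliary objects below are chosen before $N$.

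\medskip
\noindent\textbf{Proof of (1).} We work in $E$, and rescale $x_s$ and $f_s$ to have norm one. Take $4D_0$ ordered pairs $(s^{-1},s')$ involving $8D_0$ distinct symbols. At least $D_0$ of them have the same signs. By (a), the maximum of $|f_s(\beta x_{s'})|$ over these pairs is a norm on $\End(E)$. Choose $0<\kappa\le1$ such that all these norms are at least $\kappa\|\beta\|$.

Given $b\in\Gamma$, take a maximal family of disjoint pairs $(s^{-1},s')$ with $s^{-1}\ne s'$ and $|f_s(bx_{s'})|<\kappa\|b\|$. It has fewer than $4D_0$ members. Let $\Sigma(b)$ consist of $\Sigma_0$ and of the symbols in this family. By maximality,
\begin{equation}\label{eq:aligned}
|f_s(bx_{s'})|\ge\kappa\|b\|\quad\text{whenever $s^{-1}$ and $s'$ are distinct and outside }\Sigma(b).
\end{equation}

Say that a non-zero $M\in\End(E)$ is \emph{$\delta$-directed towards} $s$ if $\|M-x_s\otimes\varphi\|\le\delta\|M\|$ for some linear form $\varphi$. In that case $Mv$ is $C\delta$-directed towards $s$ for all $v\in V$. Since the $[x_s]$ are distinct, we can fix $0<\delta\le\kappa/4$ such that no map is $C\delta$-directed towards two symbols. Let $\theta(g)$ be the symbol towards which $g$ is $C\delta$-directed, and choose it arbitrarily if there is none.

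It remains to show, by descending induction on $j$, that $s_jb_j\cdots s_kb_k$ is $\delta$-directed towards $s_j$. Let $M$ be the product $s_{j+1}b_{j+1}\cdots s_kb_k$ divided by its norm. If $j<k$, the induction hypothesis and \eqref{eq:aligned} give
\[
\|f_{s_j}\circ b_jM\|\ge\big(\kappa(1-\delta)-\delta\big)\|b_j\|\ge\tfrac\kappa2\|b_j\|.
\]
If $j=k$, then $M$ is the identity, and the same lower bound follows from \eqref{eq:aligned} with any $s'\notin\Sigma(b_k)\cup\{s_k^{-1}\}$. Now a scalar multiple of $s_jb_jM$ differs from $x_{s_j}\otimes(f_{s_j}\circ b_jM)$ by $o(1)\|b_j\|$ as $N\to\infty$, uniformly in $b_j$ and $M$. This completes the induction when $N$ is large. For large $N$, the symbols are also realized by distinct elements of $\Gamma\setminus\Sigma_0$.

\medskip
\noindent\textbf{Proof of (2).} By (b), no point of $\P(E_i)$ lies in $D$ of the hyperplanes $\ker f_s$. By compactness, the same holds for small open neighborhoods $R_{s,i}$ of these hyperplanes. Let $U_{s,i}$ be the open ball of radius $1/l$ around $[x_s]$.

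We claim that the last assertion of (2) holds for some $l$. Otherwise, let $b_l$ be a counterexample for each $l$, and pass to a subsequence. If all the $b_l$ are outside $V$, then by Lemma \ref{lem:reps} we can assume that they converge in $G$ to an element other than $e$, or tend to infinity in some $\End(E_i)$ with $i\in I_0$. If all are in $V$, we can assume that they are equal to a fixed element other than $e$, or tend to infinity in some $\End(E_i)$.

An element other than $e$ is non-scalar in some $E_i$ with $i\in I_0$. Moreover, a normalized limit of matrices of determinant one tending to infinity is non-zero and singular. So in all cases there is an admissible index $i$ for which scalar multiples of $b_l$ converge to a non-scalar $\beta\in\End(E_i)$. If $b_lU_{s,i}$ meets $U_{s,i}$ for infinitely many $l$, then $\beta x_s\wedge x_s=0$. By (c), this happens for fewer than $D$ symbols $s$. This contradiction proves the claim.

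Increasing $l$, we can also make the balls $U_{s,i}$ in $\P(E)$ disjoint. Finally, $s$ maps the complement of $R_{s,i}$ into $U_{s,i}$ when $N$ is large.

\medskip
\noindent\textbf{Proof of (3).} There is $c>0$, depending only on $a$, such that $\|\Ad(a^{\mp N})Y\|\ge e^{2cN}\|p^\pm Y\|$ for all $Y\in\g$ and all large $N$. By (d), the maximum of $\|p^{\epsilon_s}\Ad(h_s^{-1})X\|$ over any $2D_0$ symbols is a norm on $\g$. So there is $\kappa'>0$, independent of $N$ and $X$, such that $\|\Ad(s^{-1})X\|\ge\kappa'e^{2cN}\|X\|$ with fewer than $2D_0$ exceptions. Put $\Lambda:=e^{cN}$. The lower bound in (3) follows for large $N$. The upper bound holds for large $N$, with $A$ depending only on $a$.

\medskip
\noindent\textbf{Proof of (4).} If $\gamma\ne e$ has length $t$ with respect to $\Sigma_0$, then $\|\Ad\gamma-1\|\ge e^{-Ct}$. This is obvious when $\Gamma$ is discrete. In the algebraic case it is Liouville's inequality: a non-zero entry of $\Ad\gamma-1$ is an element of $\K$ whose denominator and conjugates are bounded by $C^t$. For large $N$, every letter has $\Sigma_0$-length at most $CN$, with $C$ independent of the $h_s$. So (4) holds for some $A$ independent of $m$.

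\medskip
\noindent\textbf{Proof of (5).} Pull back the sets of (2) in $\P(E)$ by an orbit map. This gives sets $R_s,U_s\subset\Gamma$ with $s(\Gamma\setminus R_s)\subset U_s$. For unit vectors $\phi,\phi'\in\ell^2(\Gamma)$ we get
\[
|\langle\lambda_\Gamma(s)\phi,\phi'\rangle|\le\|\mathbf 1_{R_s}\phi\|+\|\mathbf 1_{U_s}\phi'\|.
\]
By the Cauchy--Schwarz inequality, the sum over $s\in\Sigma_1$ is at most $\sqrt{Dm}+\sqrt m$. The letters of $\Sigma_0$ contribute at most $\#\Sigma_0$.
\end{proof}

Until the end of Section \ref{sec:count}, the set $\Sigma$ is given by this proposition and $q$ is large. In particular, $m\ge q/2$.

\section{Pairings}\label{sec:pairings}

A \emph{pairing} of a word is a family of disjoint, non-crossing pairs of positions such that the two letters of each pair are mutually inverse elements of $\Sigma_1$. The \emph{content} of a pair is the product of the letters lying strictly between its two positions.

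\begin{proposition}\label{prop:pairings}
Let $g\in G$, let $L\ge1$ be an integer and let $n\ge0$ be a real number. Among the words of length $L$ with product in $gV$, all but at most $C^Lq^n$ admit a pairing with more than $n$ pairs.
\end{proposition}

\begin{proof}
Call \emph{blocks} the words obtained from the empty word by the following rules:
\begin{itemize}
\item[(i)] a concatenation of two non-empty blocks is a block;
\item[(ii)] if $b$ is a block and $s\in\Sigma(\overline b)$, then $bs$ and $s^{-1}b$ are blocks;
\item[(iii)] if $b$ is a block and $s\in\Sigma_1$, then $s^{-1}bs$ is a block.
\end{itemize}
The applications of (iii) define a pairing of the block. The construction of a block of length $l\ge1$ is described by a rooted planar tree with at most $3l$ vertices, labelled by the types of the rules used. There are at most $C^l$ such trees. Given the tree, each use of (ii) involves at most $D$ choices, and each use of (iii) at most $q$. Hence at most $C^lq^p$ blocks of length $l$ can be built with $p$ uses of (iii).

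Write a given word as $w=b_0s_1b_1\cdots s_kb_k$, where the $s_j$ are letters, the $b_j$ are possibly empty blocks, and $k$ is minimal. By minimality,
\[
s_j\notin\Sigma(\overline{b_{j-1}}),\qquad s_j^{-1}\notin\Sigma(\overline{b_j}),\qquad s_{j+1}\ne s_j^{-1}.
\]
Indeed, if one of these conditions failed, a rule would absorb $s_j$ into a block. In particular $s_j\in\Sigma_1$. If $\overline w\in gV$, then $g\in\overline wV$, and Proposition \ref{prop:set}(1) gives
\[
s_j=\theta\Big(\big(\overline{b_0s_1\cdots b_{j-1}}\big)^{-1}g\Big).
\]
So $w$ is determined by $g$ and the blocks $b_0,\dots,b_k$.

There are at most $4^L$ ways to choose the lengths of these blocks and the number of uses of (iii) in each. If $w$ has no pairing with more than $n$ pairs, then (iii) is used at most $n$ times in total. The bound follows.
\end{proof}

\section{Random conjugations}\label{sec:conj}

A \emph{pattern} is a finite string of elements of $\Gamma$, called \emph{constants}, and of well-nested pairs of brackets. We \emph{fill} it by replacing each pair of brackets $[\,\cdots]$ with $s^{-1}\cdots s$. The letters $s$ are chosen independently and uniformly in $\Sigma_1$.

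Given $\Omega\subset\Gamma$, let $\nu^\Omega_\tau$ be the law of the product of the filled pattern $\tau$, restricted to the event that the content of every pair of brackets lies in $\Omega$. This measure has mass at most one. It equals $\delta_e$ for the empty pattern and $\delta_\gamma$ for a single constant $\gamma$. In general,
\begin{equation}\label{eq:recursion}
\nu^\Omega_{\tau\tau'}=\nu^\Omega_\tau*\nu^\Omega_{\tau'}\qquad\text{and}\qquad
\nu^\Omega_{[\tau]}=\frac1m\sum_{s\in\Sigma_1}\delta_{s^{-1}}*\big(\nu^\Omega_\tau\big|_\Omega\big)*\delta_s .
\end{equation}

\subsection{Anti-concentration}

\begin{proposition}\label{prop:powers}
If $\tau$ has $n$ pairs of brackets, then for all $\gamma\in\Gamma$ and $g\in G$,
\[
\nu_\tau^{\Gamma\setminus\{e\}}(\gamma)\le(Cq^{-1/3})^n\qquad\text{and}\qquad
\nu_\tau^{\Gamma\setminus V}(gV)\le C\,(Cq^{-1/3})^n.
\]
\end{proposition}

\begin{proof}
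For the first bound, put $H=\Gamma$ and $\Omega=\Gamma\setminus\{e\}$. For the second, put $H=G$ and $\Omega=\Gamma\setminus V$. Let $\lambda$ be the left regular representation of $H$. On positive measures, the norm $\|\lambda(\nu)\|$ is monotone, submultiplicative and at most $|\nu|$. It also controls the quantities to be estimated, because
\[
\nu(\gamma)\le\|\lambda_\Gamma(\nu)\|\qquad\text{and}\qquad
\nu(gV)\operatorname{vol}(V)\le\langle\lambda_G(\nu)\mathbf 1_V,\mathbf 1_{gV^2}\rangle\le C\|\lambda_G(\nu)\|.
\]

Call $(b,s)\in\Omega\times\Sigma_1$ \emph{regular} if $bU_{s,i(b)}\cap U_{s,i(b)}=\varnothing$. Write the bracket operation in \eqref{eq:recursion} as $\mathcal K'+\mathcal K''$, where
\[
\mathcal K'\nu:=\frac1m\sum_{(b,s)\text{ regular}}\nu(b)\,\delta_{s^{-1}bs}
\]
and $\mathcal K''$ is the same sum over the other pairs in $\Omega\times\Sigma_1$. Neither operation increases $|\nu|$ or $\|\lambda(\nu)\|$. We claim that
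\begin{equation}\label{eq:two-gains}
|\mathcal K''\nu|\le Cq^{-1}|\nu|\qquad\text{and}\qquad\|\lambda(\mathcal K'\nu)\|\le Cq^{-1/2}\|\lambda(\nu)\|.
\end{equation}

The first inequality follows from Proposition \ref{prop:set}(2). For the second, fix an index $i$ of the form $i(b)$ with $b\in\Omega$. The group $H$ acts on $\P(E_i)$. Choose $o\in\P(E_i)$ and put $R_s:=\{y\in H:yo\in R_{s,i}\}$.

Let $(b,s)$ be regular with $i(b)=i$. For $y\in H$, the points $y$ and $s^{-1}bsy$ cannot both lie outside $R_s$. Otherwise $syo$ and $bsyo$ would both belong to $U_{s,i}$. Let $\nu_{s,i}$ be the restriction of $\nu$ to the elements $b$ of this kind. For unit vectors $\phi,\phi'\in L^2(H)$ we obtain
\[
\big|\langle\lambda(\delta_{s^{-1}}*\nu_{s,i}*\delta_s)\phi,\phi'\rangle\big|
\le\|\lambda(\nu)\|\big(\|\mathbf 1_{R_s}\phi\|+\|\mathbf 1_{R_s}\phi'\|\big).
\]
No point lies in more than $D$ of the $R_s$, so the sum over $s$ is at most $2\sqrt{Dm}\,\|\lambda(\nu)\|$. Summing over $i$ and dividing by $m$ proves \eqref{eq:two-gains}.

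Now expand $\nu_\tau^\Omega$ as a sum of $2^n$ measures, by choosing $\mathcal K'$ or $\mathcal K''$ at each pair of brackets. A term using $\mathcal K''$ at least $n/3$ times has mass at most $(Cq^{-1})^{n/3}$. Any other term uses $\mathcal K'$ at least $2n/3$ times, so its image under $\lambda$ has norm at most $(Cq^{-1/2})^{2n/3}$. Hence $\|\lambda(\nu^\Omega_\tau)\|\le(Cq^{-1/3})^n$.
\end{proof}

\subsection{Contents close to the identity}

The next estimate deals with the density of $\Gamma$. When there are few constants, it is exponentially unlikely that all the contents are close to $e$ without being equal to $e$.

\begin{proposition}\label{prop:multiscale}
There is $0<\beta<1$, independent of $q$, with the following property. Let $\Omega=(\Gamma\cap V)\setminus\{e\}$. If a pattern $\tau$ has $n$ pairs of brackets and $k$ constants, all of them in $\Sigma$, then
\[
|\nu_\tau^\Omega|\le q^{\,k-\beta n}.
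\]
\end{proposition}

\begin{proof}
Write $\nu_\tau$ for $\nu_\tau^\Omega$. If some pair of brackets is empty, then $\nu_\tau=0$. We may therefore assume that $\tau$ is non-empty and has no empty pair. In particular $k\ge1$.

Put $V_j:=B(r\Lambda^{1-j})$ for $j\ge1$ and $V_j:=G$ for $j\le0$. Write $\Col_j$ for $\Col_{V_j}$, so that $\Col_0(\nu)=|\nu|^2$. For integers $j$ and $l\ge0$ we have
\begin{equation}\label{eq:right}
\|\Ad g\|\le\Lambda^l\quad\Longrightarrow\quad gV_jg^{-1}\subset V_{j-l}\quad\text{and}\quad\Col_j(\nu*\delta_g)\le\Col_{j-l}(\nu).
\end{equation}

We first show that, for all $j\ge0$,
\begin{equation}\label{eq:bracket}
\Col_j(\nu_{[\tau]})\le C_0\Big(\Col_{j+1}(\nu_\tau)+\frac Dm\Col_{j-A}(\nu_\tau)\Big).
\end{equation}
For $j=0$, the left side is $\nu_\tau(\Omega)^2$. This is at most $\Col_1(\nu_\tau)$ because $V^2\subset V_1$. For $j\ge1$, Lemma \ref{lem:convex} bounds the left side by
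\[
\frac{C_0}m\sum_{x,y\in\Omega}\nu_\tau(x)\nu_\tau(y)\,\#\{s\in\Sigma_1:s^{-1}x^{-1}ys\in V_j\}.
\]
By \eqref{eq:right}, the last set is empty unless $x^{-1}y\in V_{j-A}$. Write $x^{-1}y=\exp X$ with $\|X\|<r$. If $x^{-1}y\notin V_{j+1}$, then \eqref{eq:log} shows that every $s$ in this set satisfies $\|\Ad(s^{-1})X\|<\Lambda\|X\|$. There are at most $D$ such letters, by Proposition \ref{prop:set}(3). This proves \eqref{eq:bracket}.

Put $A':=2A+1$ and $\alpha:=1/(28A')$. Let $L:=2n+k$ be the length of $\tau$.

\medskip
\noindent\textbf{Claim.} For every integer $j\le3A'L$, we have
\begin{equation}\label{eq:claim}
\Col_j(\nu_\tau)\le q^{-\alpha(j+n/2)+2k-1}.
\end{equation}
The case $j=0$ gives the proposition with $\beta=\alpha/4$.

\medskip
Suppose first that $A'L\le j\le3A'L$. If $x,y$ lie in the support of $\nu_\tau$, then $x^{-1}y$ is the product of a word of length $2L$. By Proposition \ref{prop:set}(4), it belongs to $V_j$ only when $x=y$. Hence Proposition \ref{prop:powers} gives, for large $q$,
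\[
\Col_j(\nu_\tau)=\sum_\gamma\nu_\tau(\gamma)^2\le q^{-n/4}.
\]
This implies \eqref{eq:claim}, because
\[
\alpha(j+n/2)\le7\alpha A'n+3\alpha A'k\le n/4+2k-1.
\]

The case $j<0$ follows from the case $j=0$. For $0\le j<A'L$ we use induction on $L$.

\smallskip
\noindent\textbf{Case 1:} $\tau$ is a single constant. Then $\Col_j(\nu_\tau)=1\le q^{-\alpha j+1}$.

\smallskip
\noindent\textbf{Case 2:} $\tau=[\tau']$. The length of $\tau'$ is $L-2\ge L/3$. So the claim for $\tau'$ applies to $j+1$ and to $j-A$. By \eqref{eq:bracket}, we obtain \eqref{eq:claim} with the additional factor
\[
C_0\big(q^{-\alpha/2}+2Dq^{-1+\alpha A'}\big).
\]
This factor is at most one for large $q$.

\smallskip
\noindent\textbf{Case 3:} $\tau=\tau_1\tau_2$, where $\tau_1$ is non-empty and $\tau_2$ is a single constant or has the form $[\tau']$. Every $g$ in the support of $\nu_{\tau_2}$ is a letter or has the form $s^{-1}vs$ with $v\in V$. Hence $\|\Ad g\|\le\Lambda^{A'}$. By Lemma \ref{lem:convex}, left invariance and \eqref{eq:right},
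\[
\Col_j(\nu_\tau)\le C_0\min\Big\{\Col_0(\nu_{\tau_1})\Col_j(\nu_{\tau_2}),\ \Col_{j-A'}(\nu_{\tau_1})\Col_0(\nu_{\tau_2})\Big\}.
\]
We use the first bound if $\tau_2$ has length at least $L/2$, and the second one otherwise. In either case, the induction hypothesis applies to both factors. It gives \eqref{eq:claim} with an additional factor at most $C_0q^{\alpha A'-1}$, which is at most one for large $q$.
\end{proof}

\section{Counting tight words}\label{sec:count}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Part (1) is Proposition \ref{prop:set}(5). For part (2), put $\ep:=\beta/108$, and consider the tight words of length $L$ with product in $gV$.

By Proposition \ref{prop:pairings}, all but $C^Lq^{(1-\ep)L/2}$ of them admit a pairing with fewer than $\ep L$ unpaired letters. By tightness, no pair has content $e$. Label a pair \emph{near} if its content is in $V$, and \emph{far} otherwise. There are at most $4^L$ labelled non-crossing families of pairs of positions. We fix one and count the words which realize it.

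\smallskip
\noindent\textbf{Case 1:} there are at least $6\ep L$ far pairs. Fix the unpaired letters, in at most $q^{\ep L}$ ways. This gives a pattern with at most $q^{L/2}$ fillings. We estimate the probability that a random filling has the prescribed labels and has its product in $gV$.

Assign each far pair to the smallest near pair containing it, or to the whole word if there is none. Go through the near pairs in an order compatible with inclusion, from the inside out, and finish with the whole word. At each stage, first reveal the letters of the far pairs assigned to the current near pair, and then the letters of that near pair.

At the start of a stage, all the near pairs strictly inside the current one are completely known. Treat their products as constants. The inside of the current pair is then a pattern whose brackets are the $n'$ far pairs assigned to it. Their contents must lie outside $V$, and the product of this pattern must lie in $V$, or in $gV$ at the last stage. By Proposition \ref{prop:powers}, the conditional probability of this event is at most $C(Cq^{-1/3})^{n'}$.

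Multiplying over the stages gives a probability at most $C^Lq^{-2\ep L}$. So this case contributes at most $C^Lq^{(1/2-\ep)L}$ words.

\smallskip
\noindent\textbf{Case 2:} there are fewer than $6\ep L$ far pairs. Fix the unpaired letters and the letters of the far pairs. These are $k\le13\ep L$ letters, which can be chosen in at most $q^k$ ways. We obtain a pattern with $k$ constants in $\Sigma$ and $n=(L-k)/2\ge L/4$ pairs of brackets. All the contents must lie in $V\setminus\{e\}$. By Proposition \ref{prop:multiscale}, the number of words is at most
\[
q^k\cdot q^n\cdot q^{k-\beta n}\le q^{(1/2+26\ep-\beta/4)L}=q^{(1/2-\ep)L}.
\]

In total there are at most $C^Lq^{(1-\ep)L/2}$ words. Since $C$ and $\ep$ do not depend on $q$, the theorem holds with $\eta=\ep/4$ when $q$ is large.
\end{proof}

\section{LLT on Cayley graphs}\label{sec:cayley}

Here $\Gamma$ and $\Sigma$ satisfy the assumptions of Theorem \ref{thm:criterion}, and $q=\#\Sigma$. The adjacency operator $T\phi(x):=\sum_{s\in\Sigma}\phi(xs)$ on $\ell^2(\Gamma)$ has norm $q\rho\ge\|T\delta_e\|=\sqrt q$. Together with the assumption for $L=1$, this gives
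\begin{equation}\label{eq:rho}
q^{-1/2}\le\rho\le\ep_0.
\end{equation}

A \emph{self-avoiding path} of length $L$ is a sequence $\omega=(\omega_0,\dots,\omega_L)$ of distinct elements with $\omega_{j-1}^{-1}\omega_j\in\Sigma$. Let $\mathcal S_L(\gamma)$ be the set of those going from $e$ to $\gamma$, and let $N_L(\gamma)$ be their number. Their words are tight, so $N_L\le(\ep_0/\rho)^L\le(\ep_0\sqrt q)^L$. We can thus define
\[
Y(\gamma):=\sum_{L\ge0}\Big(\frac{36}{\sqrt q}\Big)^LN_L(\gamma)<\infty.
\]
We will prove the following more precise form of Theorem \ref{thm:criterion}.

\begin{theorem}\label{thm:precise}
If $\ep_0$ is small enough, there are a constant $C$ and a function $h$ on $\Gamma$ such that $0<h\le CY$ and
\[
\big|\rho^{-n}n^{3/2}\mu^{*n}(\gamma)-h(\gamma)\big|\le\frac{C\,Y(\gamma)}n\qquad\text{for all }\gamma\in\Gamma\text{ and } n\ge1.
\]
\end{theorem}

\subsection{An equation for the Green function}
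Let $W_n(\gamma):=q^n\mu^{*n}(\gamma)$ be the number of paths of length $n$ from $e$ to $\gamma$. For small $t\in\C$, put $\oG_t(\gamma):=\sum_nW_n(\gamma)t^n$. For a function $F$ on $\Gamma$ and a self-avoiding path $\omega$ of length $L$, write
\[
{\det}_\omega F:=\det\big(F(\omega_i^{-1}\omega_j)\big)_{0\le i,j\le L}.
\]
The next identity is a standard property of loop erasure. We recall its proof.

\begin{lemma}\label{lem:det}
For small $t$, we have $\oG_t(\gamma)=\sum_{L\ge0}t^L\sum_{\omega\in\mathcal S_L(\gamma)}\det_\omega\oG_t$.
\end{lemma}

\begin{proof}
For $U\subset\Gamma$, let $\oG^U(x,y)$ be the generating function of the paths from $x$ to $y$ which stay in $U$. Cut a path from $e$ to $\gamma$ at its last visit to $\omega_0=e$. Let $\omega_1$ be the next vertex, cut at the last visit to $\omega_1$, and continue. This bijection gives
\[
\oG_t(\gamma)=\sum_{L\ge0}t^L\sum_{\omega\in\mathcal S_L(\gamma)}\ \prod_{j=0}^L\oG^{\Gamma\setminus\{\omega_0,\dots,\omega_{j-1}\}}(\omega_j,\omega_j).
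\]
Cutting at the first visit to $x\in U$ gives
\[
\oG^{U\setminus\{x\}}(y,z)=\oG^U(y,z)-\frac{\oG^U(y,x)\,\oG^U(x,z)}{\oG^U(x,x)}.
\]
So the factors of the above product are the successive pivots of Gaussian elimination in the matrix $(\oG_t(\omega_i^{-1}\omega_j))$. Their product is its determinant.
\end{proof}

\subsection{The function space $\Bc$}
We need a norm which controls these determinants, but which is weak enough for the analytic continuation of the Green function to have finite norm. Let $\Bc$ be the space of functions $F:\Gamma\to\C$ for which
\[
\|F\|_\Bc^2:=\sup_X\frac1{\#X}\sum_{x,y\in X}|F(x^{-1}y)|^2
\]
is finite, where $X$ ranges over the non-empty finite subsets of $\Gamma$. This norm is monotone in $|F|$ and satisfies $\|F\|_\infty/\sqrt2\le\|F\|_\Bc\le\|F\|_{\ell^2}$. It makes $\Bc$ a Banach space.

\begin{lemma}\label{lem:B}
For every self-avoiding path $\omega$ of length $L$, we have $|\det_\omega F|\le\|F\|_\Bc^{L+1}$. Moreover, $\|N_L\|_\Bc\le(\ep_0q)^{L/2}$.
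\end{lemma}

\begin{proof}
By Hadamard's inequality, $|\det_\omega F|^2$ is at most the product of the squared norms of the rows. The arithmetic mean of these squared norms is at most $\|F\|_\Bc^2$. This gives the first bound. For the second, we use $N_L^2\le(\ep_0/\rho)^LW_L$ and
\[
\sum_{x,y\in X}W_L(x^{-1}y)=\langle T^L\mathbf 1_X,\mathbf 1_X\rangle\le(q\rho)^L\,\#X.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:analytic}
For small $\ep_0$, there are holomorphic functions $\Phi$ and $u\mapsto F_u(\gamma)$, $\gamma\in\Gamma$, on the disc $\{|u|<4\}$, real on the real axis, such that:
\begin{enumerate}
\item $F_u(e)=1$ and $|F_u(\gamma)|\le Y(\gamma)$;
\item $\Phi(0)=1$ and $\Phi(u)=1+u^2+O(\ep_0)$, with an absolute implied constant;
\item for small $t$ and $u=\sqrt q\,t\,\oG_t(e)$, we have $\oG_t(\gamma)=\Phi(u)F_u(\gamma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $|u|<4$ and $f$ in the closed unit ball of $\Bc$, define
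\[
(\oT_uf)(\gamma):=\sum_{L\ge1}\Big(\frac u{\sqrt q}\Big)^L\sum_{\omega\in\mathcal S_L(\gamma)}{\det}_\omega(\delta_e+f).
\]
By Lemma \ref{lem:B}, the polynomial $f\mapsto\det_\omega(\delta_e+f)$ is bounded by $3^{L+1}\le9^L$ on the ball of radius two. By Cauchy's estimate on complex lines, it is also $9^L$-Lipschitz on the unit ball. Therefore both $\|\oT_uf\|_\Bc$ and the Lipschitz constant of $\oT_u$ are at most
\[
\sum_{L\ge1}\Big(\frac{36}{\sqrt q}\Big)^L\|N_L\|_\Bc\le\sum_{L\ge1}(36\sqrt{\ep_0})^L=O(\sqrt{\ep_0}).
\]
So $\oT_u$ has a unique fixed point $f_u$ in the unit ball, and $\|f_u\|_\Bc=O(\sqrt{\ep_0})$. It is the uniform limit of the iterates of $0$. Hence each $f_u(\gamma)$ is holomorphic in $u$ and real for real $u$. Put
\[
F_u:=\delta_e+f_u\qquad\text{and}\qquad\Phi(u):=1+\frac u{\sqrt q}\sum_{s\in\Sigma}F_u(s).
\]
Part (1) follows from the fixed point equation.

For (2), insert that equation in the definition of $\Phi$. The letter $e$ contributes $u/\sqrt q=O(\ep_0)$, by \eqref{eq:rho}. The paths of length one contribute
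\[
\frac{u^2}q\sum_{s\ne e}\big(1-f_u(s)f_u(s^{-1})\big)=u^2+O(\ep_0).
\]
A self-avoiding path of length $L\ge2$ from $e$ to $s\in\Sigma$ closes up to a simple cycle. This is a tight word of length $L+1$ with product $e$, so $\sum_sN_L(s)\le(\ep_0\sqrt q)^{L+1}$. These paths therefore contribute at most $\sum_{L\ge2}(36\ep_0)^{L+1}=O(\ep_0)$.

For (3), divide the identity of Lemma \ref{lem:det} by $\oG_t(e)$. It then says that $\oG_t/\oG_t(e)-\delta_e$ is fixed by $\oT_u$. For small $t$ this function is small in $\ell^2$, hence in $\Bc$, so it equals $f_u$. Finally,
\[
\oG_t(e)=1+t\sum_{s\in\Sigma}\oG_t(s)=\Phi(u).\qedhere
\]
\end{proof}

\subsection{The saddle point}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Put $H_\gamma(u):=\Phi(u)F_u(\gamma)$ and $J(u):=\Phi(u)/u$. For small $t$ we have $u=\sqrt q\,t\,\Phi(u)$ and $\oG_t(\gamma)=H_\gamma(u)$. Lagrange's inversion formula gives, for $n\ge1$,
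\begin{equation}\label{eq:lagrange}
q^{-n/2}W_n(\gamma)=\frac1{2\pi in}\oint H_\gamma'(u)\,J(u)^n\,du .
\end{equation}
The contour is any positively oriented circle around $0$ inside $\{|u|<4\}$.

On the annulus $1/2\le|u|\le2$, the function $J$ and its first derivatives are within $O(\ep_0)$ of those of $u+1/u$. So $J$ has real non-degenerate critical points $u_\pm=\pm1+O(\ep_0)$. The numbers $J(u_\pm)$, $J''(u_\pm)$ and $\Phi'(u_\pm)$ are all $\pm2+O(\ep_0)$.

Take for contour the circle with diameter $[u_-,u_+]$, parametrized by its angle $\vartheta$. On this circle, $|J|^2$ is $C^2$-close to $4\cos^2\vartheta$ and is even around $0$ and $\pi$. It is therefore strictly concave on the arcs $|\vartheta|\le\pi/8$ and $|\vartheta-\pi|\le\pi/8$, with maxima at their centers. Elsewhere it is smaller than both maxima. We also have $|H_\gamma|\le CY(\gamma)$ on $\{|u|<4\}$. The saddle point method, applied to \eqref{eq:lagrange}, now gives
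\begin{equation}\label{eq:saddle}
q^{-n/2}W_n(\gamma)=n^{-3/2}\sum_\pm J(u_\pm)^n\Big(c_\pm H_\gamma'(u_\pm)+O\big(Y(\gamma)/n\big)\Big),
\end{equation}
uniformly in $\gamma$, where $c_\pm:=\pm\big(J(u_\pm)/2\pi J''(u_\pm)\big)^{1/2}$. For $\gamma=e$, both coefficients $c_\pm\Phi'(u_\pm)$ are positive.

Next we compare the two critical values. Since $e\in\Sigma$, the self-adjoint operator $T-1$ has non-negative entries. So its norm belongs to its spectrum. Consequently the spectrum of $T$ lies in $[2-q\rho,q\rho]$ and contains $q\rho$. As $T$ commutes with left translations, this spectrum is the support of the spectral measure of $\delta_e$. It follows that $W_{n+1}(e)/W_n(e)\to q\rho$. This is compatible with \eqref{eq:saddle} only if
\[
|J(u_-)|<J(u_+)=\sqrt q\,\rho.
\]

The required estimate now follows from \eqref{eq:saddle}, with $h(\gamma):=c_+H'_\gamma(u_+)$. We have $0\le h\le CY$ and $h(e)>0$. Finally, if $\mu^{*l}(\gamma)>0$, then the inequality $\mu^{*(n+l)}(\gamma)\ge\mu^{*n}(e)\mu^{*l}(\gamma)$ shows that $h(\gamma)>0$.
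\end{proof}

\section{LLT on the Lie group}\label{sec:LLT}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume first that $G$ has trivial center. Enlarge the given finite set to a finite symmetric generating set $\Sigma_0\ni e$, and apply Theorem \ref{thm:count}. Put $\rho:=\|\lambda_\Gamma(\mu)\|$. For large $q$ we have $q^{1/2-\eta}\le\ep_0/\rho$, so Theorem \ref{thm:precise} applies. Self-avoiding paths are tight. Hence, for large $q$ and all $g\in G$,
\[
\sum_{\gamma\in\Gamma\cap gV}Y(\gamma)\le\sum_{L\ge0}(36q^{-\eta})^L\le2.
\]
A compact set $Q$ is covered by finitely many left translates of $V$. Summing the estimates of Theorem \ref{thm:precise} over $\Gamma\cap gQ$ gives the result.

In general, let $Z$ be the center of $G$. Apply the above to the image of $\Gamma$ in $G/Z$, and let $\Sigma$ be the full preimage in $\Gamma$ of the resulting set. For $n\ge1$, the probability $\mu^{*n}(\gamma)$ is the corresponding probability in the quotient divided by $\#(\Gamma\cap Z)$. The theorem follows.
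\end{proof}

Corollary \ref{cor:lattice} is a special case, because lattices in $G$ are finitely generated, and are Zariski dense by Borel's density theorem.

\begin{proof}[Proof of Corollary \ref{cor:dense}]
(1) The conditional probability tends to $h(e)/\sum_{\gamma\in\Gamma\cap Q}h(\gamma)>0$. Every non-zero vague limit point of a normalization of $\mu^{*n}$ is a multiple of $\sum_\gamma h(\gamma)\delta_\gamma$, so it is atomic. The same argument applies on the symmetric space, since the projection from $G$ is proper.

(2) Kesten's formula $\|\lambda_\Gamma(\mu)\|=\lim_n\mu^{*2n}(e)^{1/2n}$ gives $\|\lambda_\Gamma(\mu)\|=\rho$. For a non-negative unit vector $\phi\in L^2(G)$ we have $\|\lambda_G(\mu)^n\phi\|^2\ge\mu^{*2n}(e)$. Hence
\begin{equation}\label{eq:norms}
\|\lambda_G(\mu)\|\ge\|\lambda_\Gamma(\mu)\|,
\end{equation}
and this holds for any finitely supported symmetric measure. Conversely, if $\phi$ is supported by a compact set $Q$, then
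\[
\|\lambda_G(\mu)^n\phi\|^2\le\mu^{*2n}(QQ^{-1})\|\phi\|^2=O(\rho^{2n}).
\]
So the spectral measure of $\phi$ is carried by $[-\rho,\rho]$. Such vectors are dense, and therefore $\|\lambda_G(\mu)\|\le\rho$.

(3) We use \cite[Theorem 1.1]{Kog22}. It applies to measures with a finite second moment whose support generates a dense semigroup. It states that if the essential spectral radius of $\oP$ is smaller than its spectral radius, then \eqref{eq:bougerol} holds on the symmetric space, with a positive continuous density. By (1), this conclusion fails here. As $\oP$ is self-adjoint, its spectral radius is its norm.
\end{proof}

We end by showing that Theorem \ref{thm:main} does not extend to all finitely generated dense subgroups.

\begin{proposition}\label{prop:liouville}
The group $G=\SL_2(\R)$ contains a dense free subgroup $\Gamma$ of rank two such that $\|\lambda_G(\mu)\|>\|\lambda_\Gamma(\mu)\|$ for the uniform measure $\mu$ on every finite symmetric generating set. In particular, no such set satisfies the conclusion of Theorem \ref{thm:main}.
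\end{proposition}

\begin{proof}
Let $F_2$ be the free group of rank two. Let $\mathcal U\subset G^2$ be the open set of homomorphisms $\pi:F_2\to G$ which send the first generator to a matrix with trace in $(-2,2)$. Fix a finite symmetric generating set of $F_2$, with uniform measure $\mu$.

The function $\pi\mapsto\|\lambda_G(\pi_*\mu)\|$ is lower semicontinuous. So the condition $\|\lambda_G(\pi_*\mu)\|>\|\lambda_{F_2}(\mu)\|$ is open. It holds on the dense subset of $\mathcal U$ where the image of the first generator has finite order. Indeed, $\ker\pi$ is then non-amenable, so passing to the quotient $\pi(F_2)$ strictly increases the spectral radius by Kesten's theorem \cite{Kes59}, and we conclude with \eqref{eq:norms}.

There are countably many generating sets. By Baire's theorem, the strict inequality holds for all of them on a residual subset of $\mathcal U$. Being injective with Zariski dense image is also a residual condition. For such $\pi$, the image contains an elliptic element of infinite order. It is thus Zariski dense and non-discrete, hence dense. The last assertion follows from the proof of Corollary \ref{cor:dense}(2).
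\end{proof}

\end{document}
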